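# Partial regularity for the steady Navier–Stokes equations holds in dimension seven and fails in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1988 Struwe proved a partial regularity theorem for the steady Navier–Stokes equations in dimension five and asked whether it holds in higher dimensions. Dong and Strain proved it in dimension six. We settle all remaining dimensions. The theorem holds in dimension seven. In every dimension $n\ge8$ it fails: the unforced equations have arbitrarily small self-similar suitable weak solutions that are unbounded in every ball. For $n\ge8$ we also construct nonzero self-similar solutions of locally finite energy in the half-space with the no-slip condition.

## 1. Introduction

Consider
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=f,\qquad \operatorname{div}u=0\qquad\text{in }U\subset\mathbb R^n. \tag{1.1}$$
A *suitable weak solution* is a distributional solution with $u\in H^1_{\rm loc}\cap L^3_{\rm loc}$ and $p\in L^{3/2}_{\rm loc}$ such that
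$$2\int|\nabla u|^2\psi\le\int |u|^2\Delta\psi+(|u|^2+2p)\,u\cdot\nabla\psi+2f\cdot u\,\psi \tag{1.2}$$
for all nonnegative $\psi\in C_c^\infty(U)$. For $n\le6$ the $L^3$ condition is automatic. The singular set $\operatorname{Sing}u$ consists of the points that have no neighbourhood on which $u$ is essentially bounded. A solution is *self-similar* if $u$ and $p$ are homogeneous of degrees $-1$ and $-2$.

### Previous results

In dimensions $n\le4$, weak solutions in $H^1$ are regular; the case $n=4$ is due to Gerhardt [Ge]. Following Caffarelli, Kohn and Nirenberg [CKN], Struwe [St] proved for $n=5$ that a suitable weak solution is regular at $x_0$ if
$$\limsup_{r\to0}r^{4-n}\int_{B_r(x_0)}|\nabla u|^2<\varepsilon_0. \tag{1.3}$$
Consequently $\mathcal H^{n-4}(\operatorname{Sing}u)=0$. He asked whether this holds for $n\ge6$.

Dong and Strain [DS] proved it for $n=6$, the last dimension in which $H^1\subset L^3$, and left $n\ge7$ open. Boundary versions and refinements are known for $n=5,6$; see [Ka, DG, Wu, LYu]. The existence of *some* regular solution for a given force is a different problem, treated in [FR, LYa] and, in arbitrarily high dimensions, in [WY]. Luo [Lu] constructed irregular $L^2$ solutions for $n\ge4$ by convex integration, below the energy class. To my knowledge, no $H^1$ solution of the unforced equations with an interior singularity was known in any dimension.

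The natural candidates are self-similar. For $n\ge4$, every self-similar solution that is smooth away from the origin vanishes (Frehse–Růžička, Struwe, Šverák–Tsai; see [Sv]). This rigidity extends to solutions with $|u|\le C/|x|$ [BGLWX]. For $n\ge5$ it also extends to solutions that are smooth off a line and bounded by a multiple of the inverse distance to it [GLWX].

Šverák [Sv] asked whether the half-space with the no-slip condition carries a nonzero self-similar solution, since in high dimensions this would give a boundary singularity of finite energy. For $n=3$ there is no axisymmetric one [KMT], and Wang, Xie and Zhang [WXZ] construct such solutions by adding a force.

### New results

**Theorem 1.** *Let $n\ge8$ and $\eta>0$, and let $K\subset S^7$ be any nonempty closed set. There is a self-similar suitable weak solution of (1.1) in $\mathbb R^n$ with $f=0$, satisfying (1.2) with equality, such that*
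$$\int_{B_1}|\nabla u|^2+|u|^3+|p|^{3/2}<\eta,\qquad \operatorname{Sing}u=\{t\theta:t\ge0,\ \theta\in K\}\times\mathbb R^{n-8}.$$
*It is smooth outside this set. For $K=S^7$ it is essentially unbounded in every ball of $\mathbb R^n$.*

By homogeneity, $r^{4-n}\int_{B_r}|\nabla u|^2<\eta$ for every $r>0$. So the criterion (1.3) is false for $n\ge8$, and no bound on the size of the singular set holds.

**Theorem 2.** *For $n\ge8$ there is a nonzero self-similar suitable weak solution of (1.1) with $f=0$ in the half-space $\{x_8>0\}\subset\mathbb R^n$ which belongs to $H^1$ of every half-ball and has zero trace on the boundary. It is smooth up to the boundary away from $\{x_1=\dots=x_7=0\}$, and unbounded near the origin.*

**Theorem 3.** *Let $U\subset\mathbb R^7$ be open and $f\in L^\gamma(U)$ with $\gamma>7/2$.*

*(a) There is $\varepsilon_0=\varepsilon_0(\gamma)>0$ such that every suitable weak solution satisfying (1.3) is Hölder continuous near $x_0$. Hence every suitable weak solution has $\mathcal H^3(\operatorname{Sing}u)=0$.*

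*(b) If $U$ is bounded, (1.1) has a weak solution $u\in H_0^1(U)$ that is locally Hölder continuous outside a relatively closed set of finite $\mathcal H^3$ measure.*

Thus Struwe's question has a positive answer exactly when $n\le7$.

The solutions in Theorem 2 are also singular at interior points, so Šverák's question for profiles that are smooth on the closed hemisphere remains open. The singular rays in Theorem 1 extend to infinity, so the theorem concerns local regularity and does not conflict with [FR, LYa, WY].

### The mechanism

An explicit solution shows why dimension eight appears. Write $x=(x',x_n)$, $r=|x'|$ and $\beta=2(n-5)/(n-1)$, and put
$$u=\frac{\beta}{r^2}\bigl(x',-(n-3)x_n\bigr),\qquad p=\frac{(n-3)\beta-\beta^2/2}{r^2}. \tag{1.4}$$
For $r>0$ this field is divergence free. Its first $n-1$ components equal $\beta\nabla\log r$ and are balanced by $p$. The last momentum equation reduces to $(n-1)\beta=2(n-5)$. Since $|\nabla u|\sim |x_n|r^{-3}$ near the axis, this thin jet has locally finite energy for $n\ge8$, but not for $n=7$.

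In Section 3 we construct a localized jet with the same singularity and prove that its linearization is surjective. Its energy tends to zero with its width. In Section 4 we insert such jets one at a time along a dense set of rays. The gluing is in the style of Mazzeo and Pacard [MP], and the iteration has precedents in [Pa, Ri].

Theorem 3 is proved in Section 5 by evaluating the energy flux on one well-chosen sphere, which has dimension six. This device is known for scalar equations; see [FR, BS, AD]. We control the pressure on that sphere by the Hardy space estimate of [CLMS].

## 2. Reduction to a scalar equation on $S^7$

It suffices to prove Theorems 1 and 2 for $n=8$. Extending a solution as a constant in the extra variables, with zero extra components, preserves (1.1), (1.2) and homogeneity.

For a function $\varphi$ on an open subset of $S^7$, define
$$\mathcal N(\varphi)=-\Delta^2\varphi+\nabla\varphi\cdot\nabla\Delta\varphi+\tfrac16(\Delta\varphi)^2+8\Delta\varphi,$$
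where all operators are those of the sphere. Given $\kappa\in\mathbb R$ and $\theta=x/|x|$, put
$$u(x)=\frac{\nabla\varphi(\theta)-\frac16\Delta\varphi(\theta)\,\theta}{|x|},\qquad
p(x)=\frac{\frac23\Delta\varphi(\theta)-\frac12|\nabla\varphi(\theta)|^2-\frac{\kappa}{12}}{|x|^2}. \tag{2.1}$$

**Lemma 4.** *Let $\Sigma\subset S^7$ be finite. Suppose that $\varphi$ is smooth on $S^7\setminus\Sigma$, that $\mathcal N(\varphi)=\kappa$ there, and that $|\nabla^j\varphi|\le C\operatorname{dist}(\cdot,\Sigma)^{-j}$ for $j=1,2,3$. Then (2.1) is a suitable weak solution in $\mathbb R^8$ with $f=0$, and (1.2) holds with equality. The same is true for the hemisphere and the half-space.*

*Proof.* Set $a=-\Delta\varphi/6$. Away from the rays over $\Sigma$ we have $\operatorname{div}u=|x|^{-2}(\Delta\varphi+6a)=0$. At $|x|=1$,
$$\Delta_{\mathbb R^8}u=-4\nabla a+(\Delta a)\theta,\qquad
(u\cdot\nabla)u=\nabla_{\mathbb R^8}\tfrac{|u|^2}2+(\nabla\varphi\cdot\nabla a)\theta-a\nabla a .$$
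Write $p+|u|^2/2=H(\theta)/|x|^2$. The tangential and radial momentum equations become
$$\nabla H+(4-a)\nabla a=0,\qquad -\Delta a+\nabla\varphi\cdot\nabla a-2H=0.$$
By (2.1), $H=a^2/2-4a-\kappa/12$. So the first equation holds, and the second is $\mathcal N(\varphi)=\kappa$.

Let $d=\operatorname{dist}(\theta,\Sigma)$. On the unit sphere, $|u|+|p|\le Cd^{-2}$ and $|\nabla u|\le Cd^{-3}$. Since $d^{-6}\in L^1(S^7)$, we get $u\in H^1_{\rm loc}\cap L^3_{\rm loc}$ and $p\in L^{3/2}_{\rm loc}$.

Let $\zeta$ be a $0$-homogeneous cutoff that vanishes for $d\le\delta$ and equals $1$ for $d\ge2\delta$. Multiply a test function supported away from the origin by $\zeta$. The new terms in (1.1) and in the local energy identity are supported on a set of volume $O(\delta^7)$, and each has size $O(\delta^{-6})$. For the cubic term this uses that $\nabla\zeta$ is tangential, so that $|u\cdot\nabla\zeta|\le C|\nabla\varphi|/\delta\le C\delta^{-2}$. These terms therefore vanish as $\delta\to0$. Finally, cutting off at $|x|\sim\delta$ produces errors $O(\delta^4)$, by homogeneity. ∎

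## 3. The localized jet

At small scales $\mathcal N$ is modelled by the Euclidean operator
$$\mathcal N_0(\Phi)=-\Delta^2\Phi+\nabla\Phi\cdot\nabla\Delta\Phi+\tfrac16(\Delta\Phi)^2\qquad\text{on }\mathbb R^7\setminus\{0\}.$$
The equation $\mathcal N_0(\Phi)=0$ is invariant under $\Phi\mapsto\Phi(\cdot/\varepsilon)$. In this section $r$ is the radius in $\mathbb R^7$, $s=\log r$, and a prime means $\partial_s$.

For radial $\Phi$ put
$$V=\Phi',\qquad G=r^2\Delta\Phi=V'+5V,\qquad P=-V'/V,\qquad Q=-G'/G .$$
With $g=\Delta\Phi$, the equation reads $-g''-(5-V)g'+Gg/6=0$. Also $G=V(5-P)$ and $g'=-(Q+2)g$. So, where $V>0$ and $P<5$, the equation is equivalent to
$$\begin{aligned}
V'&=-PV,\\
P'&=(5-P)(Q-P),\\
Q'&=(Q+2)(Q-3)+V\Bigl(Q+\frac{7+P}6\Bigr).
\end{aligned} \tag{3.1}$$
This system has the equilibria $Z_-=(36/7,0,0)$, which corresponds to the singularity in (1.4), and $Z_+=(0,3,3)$. Put
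$$m=3-\tfrac7{12}V,\qquad \mathcal R=\{V>0,\ \ 0<P<m,\ \ -1<Q<m\}.$$

**Lemma 5.** *System (3.1) has an orbit contained in $\mathcal R$ that tends to $Z_\pm$ as $s\to\pm\infty$.*

*Proof.* We use Ważewski's shooting method. Direct calculation gives
$$(P-m)'=(5-P)(Q-P)-\tfrac7{12}PV, \tag{3.2}$$
$$(Q-m)'=(Q+m-1+V)(Q-m)+\tfrac5{12}V(m-P). \tag{3.3}$$

*Step 1: backward exits.* Suppose an orbit lies on $\partial\mathcal R$ at $s_0$, and in $\mathcal R$ for $s$ slightly larger. At $s_0$ the following hold.

- $V>0$, because the plane $V=0$ is invariant.
- $Q\ne-1$, since otherwise $Q'=-4+V(1+P)/6\le-4+24/7<0$.
- $m>0$. Otherwise $P=0$, $Q\le0$ and $0\le P'=5Q$, so the point would be the equilibrium $Z_-$.
- If $P<m$, then $Q\ne m$, by (3.3).

So either (I) $P=0<m$, or (II) $P=m>0$.

In case (I) we have $P'=5Q\ge0$. If $Q=0$, then $P''=5(7V/6-6)<0$, which is impossible. Hence $P'>0$. In case (II), (3.2) gives $(P-m)'<0$. Both exits are transversal. The points of $\mathcal R$ whose backward orbits first exit by (I), and those whose backward orbits first exit by (II), therefore form disjoint open sets.

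*Step 2: the stable manifold of $Z_+$.* The eigenvalues at $Z_+$ are $-3,-2,5$, and the linearized third equation is $\delta Q'=5\,\delta Q+\frac{14}3\delta V$. The local stable manifold is a smooth graph over $(V,P)$ and contains a segment of the invariant line $\{V=0,\ Q=3\}$. It thus has the form
$$Q=3-Vk(V,P),\qquad k(0,3)=\tfrac7{12}. \tag{3.4}$$
On it, $Q-m=o(V)$ near $Z_+$. By (3.2), $(P-m)'<0$ at its points near $Z_+$ with $V>0$ and $P=m$.

An orbit starting on this manifold near $Z_+$, with $V>0$ and $P\le m$, therefore has $P<m$ at all later times. It also has $Q<m$ initially. Otherwise (3.3) would make $Q-m$ positive and increasing at all later times, whereas $Q-m\to0$.

For small $\tau>0$, consider the arc of (3.4) given by $P=3-\tau$ and $0\le V\le12\tau/7$. Its interior lies in $\mathcal R$. The backward orbit of the endpoint $V=0$ solves $P'=(5-P)(3-P)$ and crosses $P=0$ transversally. So nearby points of the arc exit by (I). At the other endpoint, $P=m$ and $(P-m)'<0$, so nearby points exit by (II). By connectedness, some interior point of the arc never exits. Its whole orbit lies in $\mathcal R$.

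*Step 3: the backward limit.* This orbit is bounded and $V$ is decreasing. On its $\alpha$-limit set, $V$ is thus a positive constant. Invariance of that set gives successively $P=0$, $Q=0$ and $V=36/7$. ∎

Fix this orbit, and define $\Phi(r)=-\int_{\log r}^\infty V\,ds$. Then $\mathcal N_0(\Phi)=0$. Since $P\to3$ exponentially, $V=O(e^{-3s})$ as $s\to\infty$. Each derivative of $V$ equals $V$ times a polynomial in $(V,P,Q)$. Therefore
$$|\nabla^j\Phi|\le C_jr^{-j}(1+r)^{-3}\ \ (j\ge1),\qquad |\Phi|\le Cr^{-3}\ \ (r\ge1),\qquad \lim_{r\to0}r^2\Delta\Phi=\tfrac{180}7. \tag{3.5}$$
We also need a bound for $W:=-r^3\partial_r\Delta\Phi=(Q+2)V(5-P)$. Since the orbit lies in $\mathcal R$,
$$0<W\le5V(m+2)=\tfrac{60}7(3-m)(m+2)\le\tfrac{375}7. \tag{3.6}$$

Identify $\mathbb R^7\setminus\{0\}$ with the cylinder $\mathbb R_s\times S^6_\omega$. Let $H^k$ denote the Sobolev spaces of the cylinder, and put
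$$X_0=r^{1/2}H^8,\qquad Y_0=r^{-7/2}H^4 .$$
Let $L_0$ be the linearization of $\mathcal N_0$ at $\Phi$.

**Lemma 6.** *The operator $L_0:X_0\to Y_0$ has a bounded right inverse that preserves radial functions.*

*Proof.* We have $r^4L_0\psi=\mathcal B\mathcal A\psi-W\psi'$, where
$$\mathcal A=r^2\Delta=\partial_s^2+5\partial_s+\Delta_\omega,\qquad
\mathcal B=-\partial_s^2-(1-V)\partial_s-\Delta_\omega+6-2V+\tfrac13G .$$
It suffices to prove surjectivity separately on functions with zero spherical means and on radial functions.

*Zero spherical means.* Let $\|\cdot\|_*$ and $\langle\cdot,\cdot\rangle_*$ refer to $L^2(e^{-s}ds\,d\omega)$. On spherical harmonics of degree $\ell\ge1$, the symbol of $\mathcal A$ is $(\zeta-\ell)(\zeta+\ell+5)$, where $\operatorname{Re}\zeta=1/2$. Thus $\mathcal A:r^{1/2}H^{k+2}\to r^{1/2}H^k$ is invertible. Since $|\zeta-\ell|\ge|\zeta|$ and $|\zeta+\ell+5|\ge13/2$,
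$$\|\psi'\|_*\le\tfrac2{13}\|\mathcal A\psi\|_* .$$
For $\Gamma=e^{s/2}w$, integration by parts gives
$$\langle\mathcal B\Gamma,\Gamma\rangle_*=\int |w'|^2+|\nabla_\omega w|^2+\Bigl(\frac{21}4-\frac{3V}2+\frac G3-\frac{V'}2\Bigr)w^2 .$$
The coefficient in parentheses equals $\frac{21}4+\frac16V(1+P)$, which exceeds $\frac{21}4$. Now use (3.6), the inequality $\frac{375}7\cdot\frac2{13}<\frac{33}4$, and the Poincaré inequality $\int|\nabla_\omega w|^2\ge6\int w^2$. We obtain
$$\langle\mathcal B\Gamma-W(\mathcal A^{-1}\Gamma)',\Gamma\rangle_*
\ge\int|w'|^2+|\nabla_\omega w|^2-3w^2\ge\int|w'|^2+\tfrac12|\nabla_\omega w|^2 .$$
By the Lax–Milgram theorem, for $h\in Y_0$ we can solve $\mathcal B\Gamma-W(\mathcal A^{-1}\Gamma)'=r^4h$ with $\Gamma\in r^{1/2}H^1$. The coefficients and all their derivatives are bounded, so elliptic regularity gives $\psi=\mathcal A^{-1}\Gamma\in X_0$.

*Radial functions.* The map $w\mapsto\int_{-\infty}^sw$ is bounded from $r^{1/2}H^7$ to $r^{1/2}H^8$. So it suffices to solve the third-order equation
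$$\mathcal B(w'+5w)-Ww=r^4h \tag{3.7}$$
in $r^{1/2}H^7$.

At $s=+\infty$ the characteristic roots are $2,-3,-5$. At $s=-\infty$ they are the roots of
$$\mu^3+\tfrac67\mu^2-25\mu+30 .$$
This polynomial is positive at $0$ and $1$ and negative at $2$. It therefore has one negative root and two roots greater than $1$.

After conjugation by $e^{s/2}$, equation (3.7) thus has an exponential dichotomy on each half-line [Co], and can be solved there in the required space. Let $E_\pm$ be the space of homogeneous solutions with $e^{-s/2}(w,w',w'')\to0$ as $s\to\pm\infty$. Both spaces have dimension two. If $E_+\ne E_-$, they span the three-dimensional solution space, and the two half-line solutions can be matched at $s=0$. It remains to find an element of $E_+\setminus E_-$.

If $(\delta V,\delta P,\delta Q)$ solves the linearization of (3.1), then $\delta V$ is a homogeneous solution of (3.7). In the variables $a=\delta V/V$, $b=\delta P$, $c=-\delta Q$, that linearization is
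$$\begin{aligned}
a'&=-b,\\
b'&=-(5+Q-2P)b-(5-P)c,\\
c'&=(2Q-1+V)c-V\Bigl(Q+\frac{7+P}6\Bigr)a-\frac V6b .
\end{aligned}$$
All off-diagonal coefficients are nonpositive in $\mathcal R$. Hence the cone $\{a,b,c\ge0\}$ is invariant in backward time.

At a large time $s_0$, take the tangent vector to the stable manifold (3.4) with $a=1$ and $b=0$. It has $c=V(k+V\partial_Vk)>0$. The resulting solution decays as $s\to+\infty$, so $\delta V\in E_+$. For $s\le s_0$ we have $a'=-b\le0$, and hence $\delta V\ge V$. Since $V\to36/7$ as $s\to-\infty$, it follows that $\delta V\notin E_-$. ∎

## 4. Inserting jets

We treat two settings together.

- $M=S^7$.
- $M$ is the closed hemisphere $\{\theta_8\ge0\}$. All functions depend only on the distance to its pole. The unknowns satisfy $\partial_\nu\varphi=\Delta\varphi=0$ on the equator. The pole is the only singular point allowed.

For a finite set $\Sigma\subset M$, choose a smooth positive function $\sigma$ on $M\setminus\Sigma$ that equals $\operatorname{dist}(\cdot,\Sigma)$ near $\Sigma$. Define Hilbert spaces by the norms
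$$\|\psi\|_{X_\Sigma}^2=\sum_{j=1}^8\int_M|\sigma^{j-1/2}\nabla^j\psi|^2\sigma^{-7},\qquad
\|h\|_{Y_\Sigma}^2=\sum_{j=0}^4\int_M|\sigma^{j+7/2}\nabla^jh|^2\sigma^{-7}.$$
Elements of $X_\Sigma$ are taken modulo constants. These are weighted Sobolev spaces for the metric $\sigma^{-2}g_{S^7}$, which has asymptotically cylindrical ends. We use three standard facts about them.

1. Sobolev's inequality gives $|\nabla^j\psi|\le C\sigma^{1/2-j}\|\psi\|_{X_\Sigma}$ for $1\le j\le4$. In particular, $\psi$ has a limit at each point of $\Sigma$.
2. If this limit is normalized to be zero at $x_0\in\Sigma$, Hardy's inequality also controls the $j=0$ term of the norm near $x_0$. For functions supported near $x_0$, the norms are then equivalent to those of $X_0$ and $Y_0$.
3. In dimension seven $H^4$ is an algebra. Hence $\mathcal Q(\psi)=\nabla\psi\cdot\nabla\Delta\psi+\frac16(\Delta\psi)^2$ is a bounded quadratic map from $X_\Sigma$ to $Y_\Sigma$.

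Write $\mathcal N(\varphi+\psi)=\mathcal N(\varphi)+L_\varphi\psi+\mathcal Q(\psi)$. Call $(\varphi,\kappa,\Sigma)$ *admissible* if:

- $\varphi$ is smooth on $M\setminus\Sigma$ and $\mathcal N(\varphi)=\kappa$ there;
- $|\nabla^j\varphi|\le C_j\sigma^{-j}$ for all $j\ge1$, and $\sigma^2\Delta\varphi\to180/7$ at each point of $\Sigma$;
- the map $(\psi,k)\mapsto L_\varphi\psi-k$ is surjective from $X_\Sigma\times\mathbb R$ to $Y_\Sigma$.

The triple $(0,0,\emptyset)$ is admissible. Indeed, given $h$, solve $(-\Delta+8)g=h+k$, with $g=0$ on the equator in the second setting. The solution with right-hand side $1$ is positive, so $k$ can be chosen to make $\int_Mg=0$. Then solve $\Delta\psi=g$, with the Neumann condition in the second setting.

**Proposition 7.** *Let $(\varphi,\kappa,\Sigma)$ be admissible, let $x_0\notin\Sigma$, and put $\Sigma'=\Sigma\cup\{x_0\}$. For small $\varepsilon>0$ there are admissible triples $(\varphi_\varepsilon,\kappa_\varepsilon,\Sigma')$ such that, as $\varepsilon\to0$,*
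$$\kappa_\varepsilon\to\kappa,\qquad \nabla\varphi_\varepsilon\to\nabla\varphi\quad\text{in }W^{2,9/4}(M)\text{ and in }C^3_{\rm loc}(M\setminus\Sigma').$$

*Proof.* Write $X=X_{\Sigma'}$ and $Y=Y_{\Sigma'}$, and let $\sigma$ be the weight for $\Sigma'$. Constants may depend on $\varphi$ and $x_0$, but not on $\varepsilon$.

Use normal coordinates at $x_0$, with radius $r$. Near $x_0$, we say that an operator $D$ is $O(\lambda)$ if the coefficients of $r^4D$ on the cylinder, together with their derivatives, are $O(\lambda)$. On functions supported where $\lambda\le\lambda_0$, such an operator has norm $O(\lambda_0)$ from $X$ to $Y$.

*Step 1: the approximate solution.* Fix a radial cutoff $\chi$ that equals $1$ near $x_0$ and is supported in a small ball disjoint from $\Sigma$. Put
$$\tilde\varphi=\varphi+\chi\,\Phi(r/\varepsilon),\qquad \lambda_\varepsilon(r)=(1+r/\varepsilon)^{-3}.$$
By (3.5), $|\nabla^j(\tilde\varphi-\varphi)|\le C_jr^{-j}\lambda_\varepsilon$ for $j\ge1$.

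The leading terms of $\mathcal N(\tilde\varphi)-\kappa$ cancel, because $\mathcal N_0(\Phi(\cdot/\varepsilon))=0$. The remaining terms come from the smooth function $\varphi$, from the $O(r^2)$ correction to the metric, from $8\Delta$, and from $\chi$. Each is $O(r^{-3}\lambda_\varepsilon)$, with the corresponding bounds on derivatives. Hence
$$\|\mathcal N(\tilde\varphi)-\kappa\|_Y^2\le C\int_0^1r\lambda_\varepsilon^2\,\frac{dr}r\le C\varepsilon. \tag{4.1}$$

Let $L_{0,\varepsilon}$ be the linearization of $\mathcal N_0$ at $\Phi(\cdot/\varepsilon)$. In the same way,
$$L_{\tilde\varphi}-L_{0,\varepsilon}=O(r)\ \text{ near }x_0,\qquad L_{\tilde\varphi}-L_\varphi=O(\lambda_\varepsilon). \tag{4.2}$$
The second difference vanishes outside the support of $\chi$.

*Step 2: inner and outer inverses.* By Lemma 6 and scaling, $L_{0,\varepsilon}:X_0\to Y_0$ has a right inverse whose norm is independent of $\varepsilon$.

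We claim that $(\psi,k)\mapsto L_\varphi\psi-k$ is surjective from $X\times\mathbb R$ to $Y$. The Euclidean operator $\Delta^2:X_0\to Y_0$ is invertible, because its symbol
$$(\zeta-\ell)(\zeta+\ell+5)(\zeta-\ell-2)(\zeta+\ell+3),\qquad \ell\ge0,$$
has modulus comparable to $(1+|\zeta|+\ell)^4$ on $\operatorname{Re}\zeta=1/2$. Also $L_\varphi+\Delta^2=O(r)$ near $x_0$.

Given $h\in Y$, a Neumann series and a cutoff therefore produce $\psi_1\in X$ with $L_\varphi\psi_1=h$ near $x_0$. Then $h-L_\varphi\psi_1\in Y_\Sigma$. By admissibility it equals $L_\varphi\psi_2-k$ for some $\psi_2\in X_\Sigma$ and $k\in\mathbb R$. By ellipticity $\psi_2$ is smooth near $x_0$, so $\psi_2\in X$. This proves the claim. Fix a bounded right inverse.

*Step 3: patching.* Using a cutoff at scale $\sqrt\varepsilon$, split $h\in Y$ as $h_1+h_2$. Here $h_1$ is supported in $\{r\le2\sqrt\varepsilon\}$, $h_2$ vanishes in $\{r\le\sqrt\varepsilon\}$, and $\|h_i\|_Y\le C\|h\|_Y$. With the inverses of Step 2, solve
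$$L_{0,\varepsilon}\psi_1=h_1,\qquad L_\varphi\psi_2-k=h_2,\qquad \psi_2(x_0)=0 .$$
Choose radial cutoffs such that

- $\chi_1=1$ for $r\le2\sqrt\varepsilon$, and $\chi_1=0$ for $r\ge\varepsilon^{1/4}$;
- $\chi_2=0$ for $r\le\varepsilon^{3/4}$, and $\chi_2=1$ for $r\ge\sqrt\varepsilon$;
- $|(r\partial_r)^j\chi_i|\le C_j/|\log\varepsilon|$ for $j\ge1$.

Put $\psi=\chi_1\psi_1+\chi_2\psi_2$. Then $\|\psi\|_X+|k|\le C\|h\|_Y$, and
$$\begin{aligned}
L_{\tilde\varphi}\psi-k-h={}&(L_{\tilde\varphi}-L_{0,\varepsilon})(\chi_1\psi_1)+(L_{\tilde\varphi}-L_\varphi)(\chi_2\psi_2)\\
&+[L_{0,\varepsilon},\chi_1]\psi_1+[L_\varphi,\chi_2]\psi_2-(1-\chi_2)k .
\end{aligned}$$
By (4.2), the first two terms have norm $O(\varepsilon^{1/4})\|h\|_Y$. The commutators have norm $O(|\log\varepsilon|^{-1})\|h\|_Y$. Finally, $\|1-\chi_2\|_Y\to0$. A Neumann series now gives a right inverse $R_\varepsilon$ of $(\psi,k)\mapsto L_{\tilde\varphi}\psi-k$ with $\|R_\varepsilon\|\le C$.

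*Step 4: the nonlinear equation.* By (4.1) and fact 3, the map
$$(\psi,k)\mapsto-R_\varepsilon\bigl(\mathcal N(\tilde\varphi)-\kappa+\mathcal Q(\psi)\bigr)$$
is a contraction of a ball of radius $C\sqrt\varepsilon$ in $X\times\mathbb R$. Its fixed point gives $\varphi_\varepsilon=\tilde\varphi+\psi$ and $\kappa_\varepsilon=\kappa+k$ with $\mathcal N(\varphi_\varepsilon)=\kappa_\varepsilon$.

By fact 1, $|\nabla^j\psi|\le C\sqrt\varepsilon\,\sigma^{1/2-j}$ for $1\le j\le4$. Thus $\sigma^2\Delta\varphi_\varepsilon\to180/7$ at each point of $\Sigma'$. Rescaled elliptic estimates give smoothness and the bounds $|\nabla^j\varphi_\varepsilon|\le C_j\sigma^{-j}$ for all $j\ge1$. Surjectivity persists because $\|L_{\varphi_\varepsilon}-L_{\tilde\varphi}\|\le C\sqrt\varepsilon$ and $\|R_\varepsilon\|\le C$. So the new triple is admissible.

For $1\le j\le4$, the tensor $\nabla^j(\varphi_\varepsilon-\varphi)$ is bounded by $C\sigma^{-j}$ and tends to zero locally uniformly off $\Sigma'$. Since $\sigma^{-3}\in L^{9/4}(M)$, dominated convergence finishes the proof. ∎

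**Proof of Theorem 2.** Apply Proposition 7 on the hemisphere to $(0,0,\emptyset)$, with $x_0$ the pole, and use Lemma 4. On the equator we have $\Delta\varphi=0$ and $\partial_\nu\varphi=0$, and the tangential derivatives of $\varphi$ vanish by symmetry. So $u=0$ there, by (2.1). The profile of $u$ is nonzero and lies in $H^1(M)$. By homogeneity, $u$ is in $H^1$ of every half-ball and is unbounded near the origin. ∎

**Proof of Theorem 1.** Let $\theta_1,\theta_2,\dots$ be distinct points forming a dense subset of $K$, and fix $\delta>0$. Starting from $(0,0,\emptyset)$, use Proposition 7 to construct admissible triples $(\varphi_N,\kappa_N,\{\theta_1,\dots,\theta_N\})$. If $K$ is finite, the process stops and we keep the sequence constant from then on.

After stage $N$, choose for each $j\le N$ a ball $D_{j,N}\subset B_{1/N}(\theta_j)$ on which $\Delta\varphi_N>N+1$. At stage $N$, take $\varepsilon$ so small that $d_N=\varphi_N-\varphi_{N-1}$ satisfies
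$$\|\nabla d_N\|_{W^{2,9/4}}+|\kappa_N-\kappa_{N-1}|\le2^{-N}\delta,\qquad
\|\nabla d_N\|_{C^3(\{\operatorname{dist}(\cdot,K)\ge1/N\})}\le2^{-N},$$
$$\|\Delta d_N\|_{L^1}\le2^{-N}|D_{j,i}|\qquad\text{for all }j\le i<N .$$

Normalize $\varphi_N$ to have mean zero. Then $\varphi_N\to\varphi$ in $W^{3,9/4}(S^7)$ and $\kappa_N\to\kappa$. Since $W^{1,9/4}(S^7)\subset H^1\cap L^3$, the velocities (2.1) converge strongly in $H^1_{\rm loc}\cap L^3_{\rm loc}(\mathbb R^8)$, and the pressures converge strongly in $L^{3/2}_{\rm loc}$. By Lemma 4, the limit $(u,p)$ solves (1.1) and satisfies (1.2) with equality. Its norms on $B_1$ tend to zero with $\delta$.

Outside $K$ the convergence is in $C^4_{\rm loc}$, so $\varphi$ is smooth there by ellipticity. On the other hand, the average of $\Delta\varphi$ over $D_{j,N}$ exceeds $N$. Hence $x\cdot u=-\Delta\varphi/6$ is essentially unbounded near every point of the ray through $\theta_j$. Since $\operatorname{Sing}u$ is closed, it equals the cone over $K$. ∎

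## 5. Dimension seven

### An energy estimate without the $L^3$ norm

We allow a general drift $b$ in order to cover the approximations used for Theorem 3(b).

**Lemma 8.** *Let $u,b\in H^1(B_1)$ be divergence free, where $B_1\subset\mathbb R^7$, and let $f\in L^\gamma(B_1)$. Suppose that $p$, $|p||u|$ and $|b||u|^2$ are locally integrable, that $-\Delta u+(b\cdot\nabla)u+\nabla p=f$, and that (1.2) holds with $|u|^2b$ in place of $|u|^2u$. Then*
$$\int_{B_{1/2}}|\nabla u|^2\le C\|u\|_{L^2}\bigl(\|u\|_{H^1}+\|f\|_{L^\gamma}\bigr)+C\|b\|_{H^1}\|u\|_{H^1}^2,$$
*where the norms are taken over $B_1$.*

*Proof.* Put $T=\|b\|_{H^1}\|u\|_{H^1}$. Extend $u$ and $b$ to compactly supported divergence-free fields in $H^1(\mathbb R^7)$ with comparable norms. Define
$$p_1=(-\Delta)^{-1}\partial_i\partial_j(b_ju_i),\qquad p_2=\Delta^{-1}\operatorname{div}(f1_{B_1}).$$

The div–curl theorem [CLMS] states that the scalar product of a curl-free and a divergence-free $L^2$ field lies in the Hardy space, with norm at most a constant times the product of their $L^2$ norms. It applies to $\partial_i\partial_j(b_ju_i)=\sum_j\nabla b_j\cdot\partial_ju$. Riesz transforms are bounded on the Hardy space, so $\|\nabla^2p_1\|_{L^1}\le CT$. The Calderón–Zygmund inequality gives $\|p_1\|_{L^{7/5}}\le CT$. Thus
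$$\|p_1\|_{W^{2,1}(B_1)}\le CT,\qquad \|p_2\|_{L^2(B_1)}\le C\|f\|_{L^\gamma}.$$

The function $h=p-p_1-p_2$ is harmonic in $B_1$, and
$$\nabla h=\Delta u-(b\cdot\nabla)u+f-\nabla(p_1+p_2).$$
Convolving this identity with a fixed radial mollifier bounds $\nabla h$ on $B_{3/4}$. We may subtract a constant from $p$ so that $h(0)=0$. Then
$$\|p-p_1\|_{L^2(B_{3/4})}\le C\bigl(\|u\|_{H^1}+T+\|f\|_{L^\gamma}\bigr). \tag{5.1}$$

In the energy inequality, integrate the term with $\Delta\psi$ by parts once, and let radial cutoffs $\psi$ tend to $1_{B_\rho}$. For almost every $\rho$ we obtain
$$\int_{B_\rho}|\nabla u|^2\le\int_{\partial B_\rho}|u|\bigl(|\nabla u|+|p-p_1|\bigr)+\int_{\partial B_\rho}\bigl(|b||u|^2+|p_1||u|\bigr)+\int_{B_1}|f||u| .$$
By Chebyshev's inequality we can choose such a $\rho\in(1/2,3/4)$ so that the first surface integral is at most $C$ times the corresponding integral over $B_{3/4}$, and
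$$\|u\|_{H^1(\partial B_\rho)}\le C\|u\|_{H^1},\qquad \|b\|_{H^1(\partial B_\rho)}\le C\|b\|_{H^1},\qquad \|p_1\|_{W^{2,1}(\partial B_\rho)}\le CT .$$
The sphere $\partial B_\rho$ has dimension six, so on it $H^1\subset L^3$ and $W^{2,1}\subset L^{3/2}$. The second surface integral is therefore at most $CT\|u\|_{H^1}$. The other terms are bounded by the Cauchy–Schwarz inequality and (5.1). ∎

### Decay and regularity

Let $u\in H^1_{\rm loc}(U)$ be a weak solution of (1.1), and let $\mu\ge|\nabla u|^2dx$ be a Radon measure. For $B_r=B_r(x)\Subset U$, define the scale-invariant quantities
$$A(r)=r^{-5/2}\|u\|_{L^2(B_r)},\qquad E(r)=r^{-3/2}\mu(B_r)^{1/2},\qquad F(r)=r^{3-7/\gamma}\|f\|_{L^\gamma(B_r)},$$
and put $N=A+E$. Suppose that on all such balls
$$E(r/4)^2\le C_0\bigl[A(r)\bigl(N(r)+F(r)\bigr)+N(r)^3\bigr]. \tag{5.2}$$

**Proposition 9.** *There is $\varepsilon_0=\varepsilon_0(C_0,\gamma)>0$ such that $u$ is Hölder continuous near every point $x_0$ with $\limsup_{r\to0}r^{-3}\mu(B_r(x_0))<\varepsilon_0$.*

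*Proof. Step 1: decay.* We claim that there are $\vartheta,\varepsilon\in(0,1)$ such that
$$N(r)\le t\le\varepsilon\ \text{ and }\ F(r)\le\varepsilon t\quad\Longrightarrow\quad N(\vartheta r)\le t/2. \tag{5.3}$$
Take $r=1$ and $\vartheta=4^{-k}$, with $k$ chosen below. If no $\varepsilon$ works, there are counterexamples $(u_i,\mu_i,f_i,t_i)$ with $t_i\to0$ and $F_i(1)/t_i\to0$.

A subsequence of $u_i/t_i$ converges weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$ to a solution of the homogeneous Stokes system with $H^1$ norm at most $1$. This limit is bounded on $B_{1/2}$ by an absolute constant. Hence
$$a_j:=\lim_iA_i(4^{-j})/t_i\le C4^{-j}.$$
Put $e_j=\limsup_iE_i(4^{-j})/t_i$. These numbers are finite, and $e_0\le1$. By (5.2), $e_{j+1}^2\le C_0a_j(a_j+e_j)$, so $e_{j+1}\le e_j/8+C4^{-j}$. It follows that $a_k+e_k\le C_14^{-k}$, where $C_1$ depends only on $C_0$. Choosing $k$ with $C_14^{-k}<1/2$ gives a contradiction.

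*Step 2: a Morrey bound.* At $x_0$, let $S(r)$ be $r$ times the modulus of the average of $u$ over $B_r$. Poincaré's inequality gives
$$S(r/2)\le S(r)/2+CE(r),\qquad A(r)\le C\bigl(S(r)+E(r)\bigr).$$
Thus $\limsup_{r\to0}N(r)\le C\sqrt{\varepsilon_0}$. If $\varepsilon_0$ is small, there is $R>0$ such that $N(R)\le\varepsilon$ and $F(R)\le\varepsilon^2$ at every centre $x\in B_R(x_0)$.

Choose $\alpha\in(0,1)$ with $\vartheta^\alpha\ge1/2$. Since $3-7/\gamma>1$, we can iterate (5.3) with $t=\varepsilon\vartheta^{j\alpha}$ to get $N(r)\le Cr^\alpha$. With $\lambda=4-2\alpha\in(2,4)$, this yields
$$\int_{B_r(x)}|u|^2+|\nabla u|^2\le Cr^{7-\lambda}\qquad(x\in B_R(x_0),\ r\le R). \tag{5.4}$$

*Step 3: boundedness.* Let $\mathcal M^s$ be the space of functions with $\sup_{x,r}r^{\lambda-7}\int_{B_r(x)}|w|^s<\infty$, and let $I_1$ be convolution with $|x|^{-6}$. Adams' theorem [Ad] states that
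$$I_1:\mathcal M^s\to\mathcal M^{s^*},\qquad \frac1{s^*}=\frac1s-\frac1\lambda,\qquad 1<s<\lambda .$$
For $s>\lambda$, summing over dyadic annuli shows that $I_1$ maps compactly supported elements of $\mathcal M^s$ to bounded functions.

By (5.4), near $x_0$ we have $u\in\mathcal M^s$ with $1/s=1/2-1/\lambda$. In particular, $s>4>\lambda$. Let $\chi$ be a cutoff equal to $1$ near $x_0$. The Stokes fundamental solution gives
$$|u|\le CI_1(\chi|u|^2)+C$$
on a smaller neighbourhood. Indeed, the potential of $\chi f$ is bounded because $\gamma>7/2$, and the remainder solves the homogeneous Stokes system.

So, as long as $s<2\lambda$, we can improve $s$ to $\tilde s$, where
$$\frac1\lambda-\frac1{\tilde s}=2\Bigl(\frac1\lambda-\frac1s\Bigr).$$
If $s=2\lambda$ occurs, decrease $s$ slightly. After finitely many steps $s>2\lambda$, and then $u$ is bounded near $x_0$. Hölder continuity follows from the interior Stokes estimates. ∎

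**Proof of Theorem 3.** By the Vitali covering lemma, the set where $\limsup_{r\to0}r^{-3}\mu(B_r)\ge\varepsilon_0$ has $\mathcal H^3$ measure at most $C\mu(O)/\varepsilon_0$, for every open set $O$ containing it. This measure is therefore finite if $\mu$ is finite, and zero if $\mu$ is absolutely continuous.

(a) Lemma 8 with $b=u$ gives (5.2) for $\mu=|\nabla u|^2dx$. Apply Proposition 9.

(b) We use Leray's regularization and keep track of the limiting energy measure, as Wu [Wu] does in dimension six. The Schauder fixed point theorem gives divergence-free fields $u_\delta\in H_0^1(U)$ solving
$$-\Delta u_\delta+(b_\delta\cdot\nabla)u_\delta+\nabla p_\delta=f,$$
where $b_\delta$ is the mollification at scale $\delta$ of the zero extension of $u_\delta$. These fields are bounded in $H_0^1$. They satisfy the local energy identity because $b_\delta$ is smooth.

Along a subsequence, $u_\delta\to u$ weakly in $H_0^1$ and strongly in $L^2$, and $|\nabla u_\delta|^2dx$ converges weakly to a finite measure $\mu\ge|\nabla u|^2dx$. The limit $u$ is a weak solution of (1.1).

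For $\delta<r/2$, the $L^2$ norms of $b_\delta$ and $\nabla b_\delta$ on $B_{r/2}$ are bounded by those of $u_\delta$ and $\nabla u_\delta$ on $B_r$. Lemma 8, rescaled to $B_{r/2}$, therefore gives the inequality (5.2) for $u_\delta$ and $|\nabla u_\delta|^2dx$, with a uniform constant. Apply it with a radius $r'<r$, let $\delta\to0$, and then let $r'\uparrow r$. This proves (5.2) for $(u,\mu)$, and Proposition 9 completes the proof. ∎
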